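\documentclass{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{hypothesis}[theorem]{Hypothesis}
\newcommand{\E}{\mathbb E}
\newcommand{\Rm}{\mathbb R}
\newcommand{\Sm}{\mathbb S^{d-1}}
\newcommand{\one}{\mathbf 1}
\newcommand{\aver}[1]{\langle #1\rangle}
\newcommand{\mI}{\mathcal I}
\newcommand{\mC}{\mathcal C}
\newcommand{\mK}{\mathcal K}
\newcommand{\sg}{\mathsf g}
\newcommand{\spp}{\mathsf p}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\tr}{tr}

\title{Complex Gaussianity of multiply scattered Helmholtz waves}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Multiply scattered waves are expected to form speckle patterns with circular complex Gaussian statistics. This has been proved for paraxial models, which discard backscattering. We prove it for the Helmholtz equation itself, in a weakly disordered, weakly absorbing, isotropic Gaussian medium in dimensions two and three. The result holds at every prescribed observation point, up to optical depths that are a small inverse power of the disorder strength. In the diffusive regime the field converges to Berry's random wave, the scintillation index tends to one, and the Gaussian statistics are visible in a single realization of the medium.
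\end{abstract}

\section{Introduction}

A time-harmonic wave that has been scattered many times should look locally like a sum of many plane waves with independent phases. The field should then be circular complex Gaussian, its intensity should be exponentially distributed (the Rayleigh law), and its scintillation index should equal one \cite{Goodman,Shapiro,vRN}. Deep inside the medium no direction is preferred, and the expected limit is the isotropic random wave of Berry \cite{Berry}. The purpose of this paper is to derive these predictions from the Helmholtz equation.

Existing derivations use the paraxial approximation, in which one coordinate acts as time and the wave never returns to a region it has crossed. For the It\^o-Schr\"odinger model, Garnier and S{\o}lna \cite{GS} showed that fourth moments obey the Gaussian summation rule in a weak-coupling limit $\varepsilon\to0$. Bal and Nair treated all moments and obtained the Gaussian limit for broad beams and optical depths of order $(\ln\ln\varepsilon^{-1})^2$. They did so first for the It\^o-Schr\"odinger model \cite{BN1} and then for the paraxial equation with a Gaussian potential \cite{BN2}, where they note that the Helmholtz case is open. Gaussian limits in Fourier variables appear in \cite{BKR,GK}.

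Without the paraxial approximation there is no martingale structure, and moments do not satisfy closed equations. The rigorous theory for static media has concentrated on energy transport. It includes kinetic limits \cite{Spohn,EY,LS}, their statistical stability \cite{Butz}, and diffusive limits \cite{ESY,Hernandez}. Black, Drogin and Hern\'andez \cite{BDH1,BDH2} obtained the diffusive profile of the squared Green's function of the lattice Anderson model. A recent preprint \cite{OAI} addresses the spectral type of that model. The transport results concern quadratic quantities averaged over many wavelengths, and this averaging erases the speckle. Gaussian wave fields were obtained by Ingremeau and Vogel \cite{IV} in a different, semiclassical setting of randomly perturbed chaotic dynamics.

\medskip

We consider fluctuations of size $\lambda\ll1$ that vary on the scale of the wavelength, so that waves are scattered in all directions. We determine the limiting law of the field near any prescribed point, from one mean free path up to a number of mean free paths that grows like a power of $1/\lambda$. The source may be a point. To our knowledge, this law had not been derived before.

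The main difficulty is to show that the Green's function at a given pair of distant points is no larger than energy conservation suggests. We prove such a bound, sharp up to a small power of $\lambda$, without diagrammatic expansions. Three ingredients are borrowed. The use of the noncommutative Khintchine and Gaussian Poincar\'e inequalities for this type of resolvent, and the way we define the self-energy, come from \cite{BDH1,BDH2}; see also \cite{SSW}. Our ladder equation is a version of the $T$-equation of \cite{EKYY}. The last step uses the idea of second order Poincar\'e inequalities \cite{Chatterjee,NPR}.

\medskip

Section \ref{sec:main} presents the model and the results. Section \ref{sec:green} proves the pointwise bound. First and second moments are computed in section \ref{sec:second} and higher moments in section \ref{sec:higher}. Section \ref{sec:final} completes the proofs and discusses their scope.

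\section{Random wave field and main results}\label{sec:main}

\paragraph{Helmholtz model.}
Let $d\in\{2,3\}$ and normalize the wave number to one. We consider
\begin{equation}\label{eq:helm}
 \big(\Delta+1+i\eta-\lambda V(x)\big)u=-f\quad\text{in }\Rm^d,\qquad \eta=\alpha\lambda^2,\qquad \ell=\lambda^{-2}.
\end{equation}
The scattering mean free path is of order $\ell$, and $\alpha>0$ measures the absorption over that distance.

\begin{hypothesis}[Random medium]\label{hyp}\rm
$V$ is a real, centered, stationary Gaussian field. Its covariance $R(x)=\E V(0)V(x)$ is smooth, radial, compactly supported and not identically zero.
\end{hypothesis}

Almost surely $V$ is smooth and grows at most logarithmically, so $-\Delta+\lambda V$ is essentially self-adjoint. We set $z=1+i\eta$ and $G=(-\Delta+\lambda V-z)^{-1}$. Its kernel $G(x,y)=G(y,x)$ is the field at $x$ generated by a point source at $y$.

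\paragraph{Transport coefficients.}
Let $\sg_k(x)$ be the outgoing free Green's function, equal to $\frac i4H_0^{(1)}(k|x|)$ when $d=2$ and to $e^{ik|x|}/(4\pi|x|)$ when $d=3$. With $c_d=\frac14(2\pi)^{1-d}$, $\hat R(\xi)=\int R(x)e^{-i\xi\cdot x}dx$ and any $\omega\in\Sm$, define
\[
 \theta_0=\int R(x)\sg_1(x)e^{-i\omega\cdot x}dx,\qquad k_0=(z+\lambda^2\theta_0)^{1/2},
\]
\[
 \Sigma=\im\theta_0=c_d\int_{\Sm}\hat R(\omega-\omega')d\omega',\qquad
 \Sigma_{\rm tr}=c_d\int_{\Sm}\hat R(\omega-\omega')(1-\omega\cdot\omega')d\omega'.
\]
Since $\hat R\ge0$ is radial and analytic, $\hat R(\omega-\omega')>0$ for almost all pairs. Thus $\Sigma,\Sigma_{\rm tr}>0$.

Write $\hat v=v/|v|$ and $\spp_\alpha(v)=c_d|v|^{1-d}e^{-(\alpha+\Sigma)|v|}$. Paths with $n$ scattering events carry the weight
\begin{equation}\label{eq:In}
 \mI_n(r;h,h_0)=\int_{v_0+\dots+v_n=r}e^{-i\hat v_n\cdot h+i\hat v_0\cdot h_0}\prod_{j=0}^n\spp_\alpha(v_j)\prod_{j=1}^n\hat R(\hat v_j-\hat v_{j-1})\,dv_1\cdots dv_n,
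 \qquad \mC_\alpha=\sum_{n\ge1}\mI_n .
\end{equation}
Equivalently, $\mI_0+\mC_\alpha=\int_{\Sm}e^{-i\omega\cdot h}a(r,\omega)d\omega$, where $a$ solves the radiative transfer equation
\[
 \omega\cdot\nabla_ra+(\alpha+\Sigma)a=c_d\int_{\Sm}\hat R(\omega-\omega')a(r,\omega')d\omega'+c_de^{i\omega\cdot h_0}\delta_0(r).
\]
Let $\mathsf I(r)>0$ be the decaying solution of the diffusion equation
\[
 (1-\mathsf D\Delta)\mathsf I=c_d|\Sm|\,\delta_0,\qquad \mathsf D=(d\,\Sigma_{\rm tr})^{-1}.
\]
Let $\mathsf J(x)$ be the average of $e^{i\omega\cdot x}$ over $\Sm$, that is, $J_0(|x|)$ when $d=2$ and $\sin|x|/|x|$ when $d=3$. We denote by $\Psi$ the circular complex Gaussian field on $\Rm^{2d}$ with
\[
 \E\Psi(x,y)\overline{\Psi(x',y')}=\mathsf J(x-x')\,\mathsf J(y-y').
\]
It is Berry's complex random wave in each of its two variables. Here \emph{circular} means centered with $\E\Psi(x,y)\Psi(x',y')=0$.

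\paragraph{Spatially rescaled field.}
For a macroscopic position $r\ne0$ and microscopic offsets $x,y$, set
\[
 \phi^\lambda(r,x,y)=\ell^{\frac{d-1}2}G(\ell r+x,y),\qquad
 \psi^\lambda(r,x,y)=\alpha^{\frac{2-d}4}\phi^\lambda(\alpha^{-1/2}r,x,y).
\]
A tilde denotes centering, $\tilde F=F-\E F$. For fields in $(x,y)$, the symbol $\Rightarrow$ means convergence in distribution in $C^j(B)$ for every $j$ and every closed ball $B\subset\Rm^{2d}$, together with convergence of all joint moments of point values.

\paragraph{Main results.}
There is an absolute constant $\kappa_0>0$ such that the following statements hold under Hypothesis \ref{hyp} for every $0<\kappa\le\kappa_0$.

\begin{theorem}[Kinetic regime]\label{thm:kin}
Fix $\alpha>0$ and $r\neq0$. Then $\tilde\phi^\lambda(r,\cdot,\cdot)\Rightarrow\phi$ as $\lambda\to0$, where $\phi$ is the circular complex Gaussian field with
\[
 \E\phi(x,y)\overline{\phi(x',y')}=\mC_\alpha(r;x'-x,y'-y).
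\]
Moreover, $|\E\phi^\lambda(r,x,y)|^2\to\spp_\alpha(r)$.
\end{theorem}

\begin{theorem}[Diffusive regime]\label{thm:diff}
Fix $r\ne0$ and let $\lambda,\alpha\to0$ with $\alpha\ge\lambda^\kappa$. Then
\[
 \psi^\lambda(r,\cdot,\cdot)\Rightarrow\mathsf I(r)^{1/2}\,\Psi .
\]
\end{theorem}

Integration in $y$ gives the Gaussian limit of the solution of \eqref{eq:helm} for any fixed compactly supported source $f$.

\begin{corollary}[Scintillation]\label{cor:scint}
In the diffusive regime, $|\psi^\lambda(r,x,y)|^2$ converges, with all its moments, to an exponential variable of mean $\mathsf I(r)$. Hence the scintillation index $\operatorname{Var}(|\psi^\lambda|^2)/(\E|\psi^\lambda|^2)^2$ tends to $1$. In the kinetic regime, the scintillation index of $\phi^\lambda$ tends to
\[
 1-\Big(\frac{\spp_\alpha(r)}{\spp_\alpha(r)+\mC_\alpha(r;0,0)}\Big)^2 .
\]
\end{corollary}

\begin{corollary}[Speckle in a single realization]\label{cor:self}
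Let $\mathcal O$ be a nonempty bounded open set with $0\notin\overline{\mathcal O}$, and let $\Phi$ be bounded and continuous on $C(B)$. In the diffusive regime,
\[
 \frac1{|\mathcal O|}\int_{\mathcal O}\Phi\big(\mathsf I(r)^{-1/2}\psi^\lambda(r,\cdot,\cdot)\big)\,dr\longrightarrow\E\Phi(\Psi)\qquad\text{in probability.}
\]
\end{corollary}

The two limits follow from one estimate. It also covers intermediate regimes, such as $\alpha\to0$ with $r$ fixed, where the distance of observation is much smaller than the absorption length.

\begin{theorem}[Gaussian summation rule]\label{thm:rule}
Fix $K\ge1$ and $n,n'\ge0$. Let $\lambda^\kappa\le\alpha\le K$ and $K^{-1}\le|r|\le\lambda^{-\kappa}$, let all offsets lie in $B(0,K)$, and set $\sigma^2=\lambda^\kappa+\mC_\alpha(r;0,0)$. For small $\lambda$,
\begin{equation}\label{eq:mean}
 \big|\E\phi^\lambda(r,x,y)-\ell^{\frac{d-1}2}\sg_{k_0}(\ell r+x-y)\big|\le C\lambda^{1/2},
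\end{equation}
\[
 \Big|\E\prod_{j=1}^n\tilde\phi^\lambda(r,x_j,y_j)\prod_{l=1}^{n'}\overline{\tilde\phi^\lambda(r,x_l',y_l')}
 -\delta_{nn'}\sum_{\pi}\prod_{j=1}^n\mC_\alpha\big(r;x'_{\pi(j)}-x_j,y'_{\pi(j)}-y_j\big)\Big|\le C\lambda^{1/40}\sigma^{n+n'} .
\]
The sum runs over the permutations of $\{1,\dots,n\}$, and $C=C(n,n',K,\kappa,R)$.
\end{theorem}

\begin{theorem}[Pointwise bound]\label{thm:point}
There is an absolute constant $C_*$ such that, for $\lambda^\kappa\le\alpha\le K$, $q<\infty$, small $\lambda$ and all $x\ne y$,
\[
 \|G(x,y)-\E G(x,y)\|_{L^q(\Omega)}\le C(q,K,\kappa,R)\,\lambda^{1-C_*\kappa}\,|x-y|^{1-\frac d2}.
\]
\end{theorem}

By Theorem \ref{thm:kin}, this is sharp at $|x-y|\sim\ell$ up to the factor $\lambda^{-C_*\kappa}$.

\paragraph{Main steps of the derivation.}
We split the field into a coherent wave, a Skorokhod integral and a remainder that is small in $L^2(\Rm^d)$. The Skorokhod integral has the expected size in $L^{5/2}(\Rm^d)$. Hence only a small fraction of the energy lies where the field is abnormally large. With this information, the Poincar\'e inequality improves any pointwise bound by a power of $\lambda$, and iteration gives Theorem \ref{thm:point}.

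We then derive the second moments on average over thin spherical shells and remove the average by rotation invariance. Finally, the Hessian of $G(x,y)$ with respect to $V$ is smaller than the size of the field by a factor of about $\lambda$. This yields the summation rule.

\section{Pointwise estimates on the Green's function}\label{sec:green}

\subsection{Conventions and Gaussian calculus}

From now on $K$ is fixed, $R$ is supported in $B(0,K)$, $\lambda^\kappa\le\alpha\le K$ and $\lambda$ is small. We write $\|\cdot\|_p$ for the norm of $L^p(\Rm^d)$ and $\|\cdot\|$ for the operator norm on $L^2(\Rm^d)$. Inside $\|\cdot\|$, functions act by multiplication.

For deterministic $Y$, the relation $X\preceq Y$ means that
\[
 \|X\|_{L^q(\Omega)}\le C(q,K,\kappa,R)\,\lambda^{-C_0\kappa}\,Y\qquad\text{for all }q<\infty,
\]
uniformly in all other parameters, with an \emph{absolute} constant $C_0$. Finitely many such constants occur, and $\kappa_0$ is chosen last, small in terms of them. The relation is stable under products and under maxima of $\lambda^{-100}$ variables. We have $|\ln\lambda|\preceq1$ and $\eta^{-1}\preceq\ell$. A quantity is \emph{negligible} if its $L^q(\Omega)$ norms are $O(\lambda^N)$ for all $q$ and $N$.

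Suppose $X(a)\preceq1$ uniformly in $a$, and $g\ge0$ is a random function with $\int\|g(a)\|_{L^q(\Omega)}da\le C_q\lambda^{-100}$ for all $q$. By Markov's inequality, $X(a)\one_{|X(a)|>\lambda^{-(C_0+1)\kappa}}$ is negligible, so
\begin{equation}\label{eq:trunc}
 \int|X|g\le\lambda^{-(C_0+1)\kappa}\int g+\text{negligible}.
\end{equation}
We use the abbreviations
\[
 \mu=\ell^{-\frac{d-1}2},\qquad L=\lambda^{-2-2\kappa},\qquad m(x)=|x|^{-\frac{d-1}2}\aver{x/\ell}^{-2},\qquad u_y=G(\cdot,y),
\]
where $\aver x=(1+|x|^2)^{1/2}$. For a deterministic function such as $m$, we write $m_y=m(\cdot-y)$. A \emph{shell} of radius $t\ge0$ is a set $S=\{x:||x-a|-t|\le1\}$.

Realize the medium as $V=\varphi*\mathsf n$, where $\mathsf n$ is white noise and $\hat\varphi=\hat R^{1/2}$. With $\partial_bF=\delta F/\delta V(b)$, the Malliavin derivative is $DF=\varphi*\partial F$, and convolution by $\varphi$ is bounded on $L^2$. Cameron--Martin shifts change $V$ by bounded functions, so $G$ is smooth along them and
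\[
 \partial_bG(x,y)=-\lambda\,u_x(b)u_y(b).
\]
The moment bounds below then place the functionals we use in the required Malliavin--Sobolev spaces. For a random function $h$, the Skorokhod integral of $\varphi*h$ is
\[
 \int h\diamond V=\int hV-\iint R(a-b)\,\partial_bh(a)\,da\,db .
\]
We use the following standard facts, valid for $2\le q<\infty$ \cite{Nualart,NPR}:
\begin{align}
 \|\tilde F\|_{L^q(\Omega)}&\le C_q\big\|\,\|DF\|_2\big\|_{L^q(\Omega)},\label{eq:poinc}\\
 \E\Big[F\int h\diamond V\Big]&=\iint R(a-b)\,\E[h(a)\partial_bF]\,da\,db,\label{eq:ibp}\\
 \E\Big|\int h\diamond V\Big|^q&\le C_q\,\E\Big(\int|h|^2+\iint|\partial_bh(a)|^2da\,db\Big)^{q/2},\label{eq:meyer}\\
 \E[\tilde FF']&=\int_0^1\E\big[DF(\mathsf n_t)\cdot DF'(\mathsf n)\big]dt .\label{eq:cov}
\end{align}
In \eqref{eq:cov}, $\mathsf n_t=t\mathsf n+\sqrt{1-t^2}\,\mathsf n'$ with $\mathsf n'$ an independent copy of $\mathsf n$, and the dot is the bilinear pairing of $L^2$.

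\subsection{Weighted resolvent bounds}

Let $\eta_0=\lambda^{2-\kappa}$, $z_0=1+i\eta_0$ and $W=|-\Delta-z_0|^{-1/2}$, so that $\|W\|\le\ell^{1/2}$.

\begin{lemma}\label{lem:restr}
For any function $\chi$, any $s\ge1$ and any shell $S$ of radius $t$,
\[
 \|\chi W\|\preceq\|\chi\|_{d+1},\qquad \|\one_{B(a,s)}W\|\preceq s^{1/2},\qquad \|m\one_{B(0,1)}W\|\preceq1,\qquad \|\one_SW\|\preceq\aver t^{1/6}.
\]
The last bound also holds with $W$ replaced by any Fourier multiplier whose symbol is $\preceq1+||\xi|^2-\beta|^{-1/2}$, where $|\beta-4|\le1$ and $\im\beta\ge\eta$.
\end{lemma}

\begin{proof}
Let $P(\rho)$ be the spectral density of $\sqrt{-\Delta}$, with $\frac12\le\rho\le3$. The norm $\|\chi P(\rho)\bar\chi\|$ is at most $C\|\chi\|_{d+1}^2$ by the Tomas--Stein theorem \cite{Stein}. It is at most $Cs$ for $\chi=\one_{B(a,s)}$ by \cite[Theorem 7.1.26]{Hormander}. It is at most $C\|\chi\|_2^2$ because $P(\rho)$ has a bounded kernel.

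On each sector of spherical harmonics about the center of $S$, the operator $P(\rho)$ has rank one in the radial variable. Landau's bound $|J_\nu(s)|\le s^{-1/3}$ for $\nu\ge0$ \cite{Landau} therefore gives
\[
 \|\one_SP(\rho)\one_S\|\le\sup_{\nu\ge0}\rho\int_{s>0,\,|s-t|\le1}J_\nu(\rho s)^2\,s\,ds\le C\aver t^{1/3}.
\]
Integrate these bounds against the squared symbol, whose integral over $[\frac12,3]$ is $\preceq1$. For the other frequencies, the symbol of $W$ is at most $C\aver\xi^{-1}$, and the inequalities of Sobolev and (for $m$ when $d=3$) Hardy apply. For shells, boundedness of the symbol at those frequencies is enough.
\end{proof}

\begin{lemma}\label{lem:decay}
Let $V'$ be real with $|V'|\le|V|$, and let $s\ge L/2$. If $v\in L^2$ solves $(-\Delta+\lambda V'-z)v=0$ in $\{|x|>s/2\}$, then
\[
 \|v\|_{L^2(|x|>s)}\le\mathsf c_N\,s^{-N}\|v\|_2\qquad\text{for every }N.
\]
The random variable $\mathsf c_N$ has all moments and does not depend on $v$, $V'$, $s$ or $\lambda$.
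\end{lemma}

\begin{proof}
The variable $\mathsf c=1+\sup_x|V(x)|/\ln(2+|x|)$ has all moments. Fix $n$, set $b=s/(2n)$ and let $s/2\le t\le s-b$. Let $\chi$ be radial and increase linearly from $0$ at $|x|=t+1$ to $1$ at $|x|=t+b$. Multiplying the equation by $\chi\bar v$ and taking imaginary parts gives $\eta\int\chi|v|^2\le\int|\nabla\chi||v||\nabla v|$. Caccioppoli's inequality controls $\nabla v$, and also excludes a boundary term at infinity. We obtain
\[
 \int_{|x|>t+b}|v|^2\le\frac{C\mathsf c\ln s}{\eta b}\int_{|x|>t}|v|^2 .
\]
Iterate $n$ times and use $\eta s\ge\frac12s^{\kappa/3}$.
\end{proof}

For a function $\chi$, define
\[
 [\chi]=\|\chi W\|+\ell^{1/2}\|\chi\|_{L^\infty(|x|>\lambda^{-4})} .
\]
Lemma \ref{lem:restr} and a dyadic decomposition show that, for $|a|\le\lambda^{-3}$ and $s\ge1$,
\begin{equation}\label{eq:brackets}
 [1]\preceq\ell^{1/2},\qquad[\one_{B(a,s)}]\preceq s^{1/2},\qquad[m_a]\preceq1 .
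\end{equation}
The next proposition is a continuum version of the a priori bounds of \cite{BDH1,BDH2}.

\begin{proposition}\label{prop:apriori}
There is a random variable $\mathsf b\preceq1$ such that $\|\chi_1G\chi_2\|\le\mathsf b\,[\chi_1][\chi_2]$ simultaneously for all functions $\chi_1,\chi_2$.
\end{proposition}

\begin{proof}
Let $\chi_0=\one_{B(0,2\lambda^{-4})}$, $V_1=\chi_0V$ and $G_1(z)=(-\Delta+\lambda V_1-z)^{-1}$. Expanding $\mathsf n$ in an orthonormal basis gives $X:=\lambda WV_1W=\sum_jg_jA_j$, with independent standard Gaussians $g_j$ and self-adjoint $A_j$. We have $\sum_jA_j^2=\lambda^2W\chi_0Q\chi_0W$, where $Q$ is the multiplier with symbol $(2\pi)^{-d}\hat R*W^2\le C|\ln\lambda|$.

The operator $W\chi_0W$ has norm at most $\eta_0^{-1}$. Since $d\le3$, its Hilbert--Schmidt norm is at most $\lambda^{-C}$. The noncommutative Khintchine inequality \cite{LP} gives
\[
 \E\|X\|^{2n}\le\E\tr X^{2n}\le C_n\tr\Big(\sum_jA_j^2\Big)^n\le C_n'(\lambda^\kappa|\ln\lambda|)^n\lambda^{-C}.
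\]
Hence the event $\|X\|>\frac12$ has negligible probability.

Outside this event, $G_1(z_0)=W(U+X)^{-1}W$ with $U=W(-\Delta-z_0)W$ unitary. The identity
\[
 G_1(z)=G_1(z_0)+(z-z_0)G_1(z_0)\big(1+(z-z_0)G_1(z)\big)G_1(z_0)
\]
then yields $\mathsf b_1:=\|W^{-1}G_1(z)W^{-1}\|\le C\eta_0/\eta\le C\lambda^{-2\kappa}$. In all cases $\mathsf b_1\le C\eta^{-1}(1+\|V_1\|_\infty)$. Thus $\mathsf b_1\preceq1$.

By monotone convergence we may assume that the $\chi_j$ are bounded. Suppose first that they are supported in $B(0,\lambda^{-4})$. For $\|f_j\|_2=1$, put $v_j=G_1(z)\chi_jf_j$ and $V_2=V-V_1$. Two applications of the resolvent identity give
\[
 \int\chi_1f_1\,(G-G_1(z))\chi_2f_2=-\lambda\int v_1V_2v_2+\lambda^2\int V_2v_1\,G(V_2v_2).
\]
We have $\|v_j\|_2\le\mathsf b_1\ell^{1/2}[\chi_j]$. By Lemma \ref{lem:decay}, the right side is at most a negligible multiple of $[\chi_1][\chi_2]$. This proves the claim for such $\chi_j$. The parts of $\chi_j$ outside the ball are handled by $\|G\|\le\eta^{-1}$ and by $\eta\|G\chi\|^2\le\|\bar\chi G\chi\|$, which follows from $\eta G^*G=\im G$.
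\end{proof}

Let $Y$ be the kernel of $(1-\Delta)^{-1}$. It decays exponentially, lies in $L^2$ and satisfies $|Y|\le Cm$.

\begin{corollary}\label{cor:apriori}
For $s\ge L$, the $L^q(\Omega)$ norms of $\sup_{|x-y|\ge s}|G(x,y)|$ are $O(s^{-N})$ for all $N$. For $s\ge1$,
\begin{equation}\label{eq:apriori}
 \|u_y\|_2\preceq\ell^{1/2},\qquad\|u_y\|_{L^2(B(y,s))}\preceq s^{1/2},\qquad\|u_y-Y_y\|_\infty\preceq1,\qquad\|u_yG\|\preceq\ell^{5/6}.
\end{equation}
For $|x-y|\le K$, we have $\tilde G(x,y)\preceq\ell^{-1/6}|x-y|^{1-d/2}$.
\end{corollary}

\begin{proof}
By stationarity, take $y=0$. Then $u_0=Y+v$, where $v=Gf$ and $f=(1+z-\lambda V)Y$. Since $\|e^{|x|/2}f\|_2\preceq1$ and $[e^{-|x|/2}]\preceq1$, Proposition \ref{prop:apriori} gives $\|\chi v\|_2\le\mathsf b'[\chi]$ for all $\chi$, with $\mathsf b'\preceq1$. This proves the two $L^2$ bounds.

For $d\le3$ we have the interior estimate
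\begin{equation}\label{eq:interior}
 \|v\|_{L^\infty(B(a,1/2))}\le C\|v\|_{L^2(B(a,1))}+C\|\Delta v\|_{L^2(B(a,1))}.
\end{equation}
Applied to $u_0$ together with Lemma \ref{lem:decay}, it gives the decay. Applied to $v$ on polynomially many balls, it then gives $\|v\|_\infty\preceq1$. By interpolation $\|v\|_{d+1}\preceq\ell^{1/3}$, so $[u_x]\preceq\ell^{1/3}$ for $|x|\le K$. Hence $\|u_0G\|\le\mathsf b[u_0][1]\preceq\ell^{5/6}$, and
\[
 \|u_xu_0\|_2\le\|Y_xY\|_2+\|u_x-Y_x\|_\infty\|Y\|_2+\mathsf b'[u_x]\preceq|x|^{1-d/2}+\ell^{1/3}.
\]
The last claim follows from \eqref{eq:poinc} and $\lambda\ell^{1/3}=\ell^{-1/6}$.
\end{proof}

\subsection{Decomposition of the wave field}

Let $R\odot G$ be the operator with kernel $R(a-b)G(a,b)$. The operator $R\odot\E G$ is the Fourier multiplier with radial symbol
\[
 \tau(\xi)=\int R(x)\,\E G(x,0)\,e^{-i\xi\cdot x}dx .
\]
By \eqref{eq:apriori}, $|\tau|+|\nabla\tau|\preceq1$. Since $\im G\ge0$ and $\hat R\ge0$, we have $\im\tau\ge0$. Let $\theta$ be the value of $\tau$ on the unit sphere, and set
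\[
 k=(z+\lambda^2\theta)^{1/2},\qquad M=(-\Delta-k^2)^{-1}.
\]
We also write $M(x)=\sg_k(x)$ for the kernel. From $\im k^2\ge\eta$ and $|k^2-z_0|\preceq\lambda^2$ we get
\begin{equation}\label{eq:M}
 M(x)\preceq m(x),\qquad\|W^{-1}MW^{-1}\|\preceq1,\qquad\|M(\tau-\theta)\|\preceq1 .
\end{equation}
The last bound holds because $\tau-\theta$ vanishes on the unit sphere. The equation $(-\Delta-k^2)u_y=\delta_y-\lambda Vu_y-\lambda^2\theta u_y$ now takes the form
\begin{equation}\label{eq:dec}
 u_y=M_y+Z_y+w_y,\qquad Z_y(x)=-\lambda\int(M_xu_y)\diamond V,\qquad w_y=\lambda^2M\big(R\odot\tilde G+\tau-\theta\big)u_y .
\end{equation}
Since $\E Z_y=0$, we have $\E w_y(x)=\E G(x,y)-M(x-y)$.

\begin{lemma}\label{lem:rem}
Suppose that $\tilde G(x,y)\preceq\epsilon|x-y|^{1-d/2}$ for $|x-y|\le K$, where $\lambda\le\epsilon\le1$. Then, for all $x,y$ and every shell $S$ of radius $t$,
\[
 \|w_y\|_2\preceq\epsilon\ell^{1/2},\qquad\|w_y\|_{L^2(S)}\preceq\epsilon\aver t^{1/6},\qquad \E w_y(x)\preceq\epsilon\aver{x-y}^{\frac16-\frac{d-1}2}.
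\]
\end{lemma}

\begin{proof}
By the Cauchy--Schwarz inequality, \eqref{eq:trunc} and \eqref{eq:apriori},
\[
 \|(R\odot\tilde G)u_y\|_2^2\le C\int\|\tilde G(\cdot,b)\|^2_{L^2(B(b,K))}|u_y(b)|^2db\preceq\epsilon^2\ell .
\]
So \eqref{eq:M} gives $\|\chi w_y\|_2\preceq\epsilon\|\chi W\|+\lambda$ for deterministic $|\chi|\le1$. This proves the first two bounds. We also obtain $\|(\Delta+k^2)w_y\|_2\preceq\lambda$.

The functions $\E w_0$ and $(\Delta+k^2)\E w_0$ are radial. For a radial function, the $L^2$ norm on $B(x,1)$ is at most $C\aver x^{-(d-1)/2}$ times the norm on the centered shell of radius $|x|$. The third bound now follows from \eqref{eq:interior}.
\end{proof}

By Corollary \ref{cor:apriori}, the lemma applies with $\epsilon=\ell^{-1/6}$. We next show that the set where $|u_y|\gg\mu$ carries little energy.

\begin{lemma}\label{lem:ui}
Uniformly in $A\ge1$,
\[
 F_A:=\big\|(|u_y|-A\mu)_+\big\|_2\preceq\ell^{1/2}\big(\ell^{-1/6}+A^{-1/4}\big).
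\]
\end{lemma}

\begin{proof}
Let $\nu(a)=|u_y(a)|^2+\lambda^2\int|G(a,b)|^2|u_y(b)|^2db$. By \eqref{eq:trunc} and \eqref{eq:apriori}, $\lambda^2\|\nu\|_1\preceq1$. Inequality \eqref{eq:meyer} and Young's inequality give
\[
 \E\|Z_y\|_{5/2}^{5/2}\le C\,\E\big\||M|^2*(\lambda^2\nu)\big\|_{5/4}^{5/4}\le C\|M\|_{5/2}^{5/2}\,\E\|\lambda^2\nu\|_1^{5/4}.
\]
Moreover $\|M\|_{5/2}^{5/2}\preceq\|m\|_{5/2}^{5/2}\le C\ell\mu^{1/2}$. Since $(s-T)_+^2\le T^{-1/2}s^{5/2}$ for $s,T>0$, the decomposition \eqref{eq:dec} yields
\[
 \E F_A\le\E\|w_y\|_2+(A\mu)^{-1/4}\big(\E\|M_y+Z_y\|_{5/2}^{5/2}\big)^{1/2}\preceq\ell^{1/3}+A^{-1/4}\ell^{1/2}.
\]
Next, $F_A$ is a $1$-Lipschitz function of $u_y\in L^2$, and the derivative of $u_y$ in the direction $V'$ is $-\lambda G(u_yV')$. Hence $\|DF_A\|_2\le C\lambda\|u_yG\|\preceq\ell^{1/3}$, and \eqref{eq:poinc} concludes the proof.
\end{proof}

\subsection{Proof of Theorem \ref{thm:point}}

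For $\Lambda=\Lambda(\lambda)\ge1$, say that $H(\Lambda)$ holds if
\[
 \|\tilde G(x,y)\|_{L^q(\Omega)}\le C_q\,\Lambda\lambda|x-y|^{1-d/2}\qquad\text{for all }q\text{ and all }x\neq y.
\]
By Corollary \ref{cor:apriori}, $H(\lambda^{-3})$ holds, and pairs with $|x-y|\ge L$ satisfy the inequality with $\Lambda=1$.

Assume $H(\Lambda)$ and write $\mathsf d_x=u_x-M_x$. Lemma \ref{lem:rem} with $\epsilon=\min(\Lambda\lambda,\ell^{-1/6})$ gives $\mathsf d_x(a)\preceq\Lambda\lambda|x-a|^{1-d/2}$. We also know that $\|\mathsf d_x\|_2\preceq\ell^{1/2}$.

Let $t=|x-y|\le L$ and $\gamma=\lambda t^{1-d/2}$, so that $\mu\preceq\gamma$. By \eqref{eq:poinc} and symmetry, we must estimate $\lambda^2\int_{\mathcal H}|u_x|^2|u_y|^2$ on the half space $\mathcal H=\{a:|a-x|\ge|a-y|\}$. There, $|a-x|\ge\max(t/2,|a-y|)$.

Consider first the part $M_x$ of $u_x$. On $B(y,1)$ we have $u_y\preceq1+|Y_y|$, and the contribution is $\preceq\lambda^2t^{2-d}$. By \eqref{eq:apriori}, each dyadic annulus $s/2<|a-y|\le s$ with $s\ge2$ contributes $\preceq\lambda^2s\max(s,t)^{1-d}\aver{s/\ell}^{-4}$. Summing,
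\[
 \lambda^2\int_{\mathcal H}|M_x|^2|u_y|^2\preceq\gamma^2 .
\]
For the other part, note that $\mathsf d_x\preceq\Lambda\gamma$ on $\mathcal H$. By \eqref{eq:trunc} and Lemma \ref{lem:ui},
\begin{align*}
 \lambda^2\int_{\mathcal H}|\mathsf d_x|^2|u_y|^2
 &\le2\lambda^2A^2\mu^2\|\mathsf d_x\|_2^2+2\lambda^2\int_{\mathcal H}|\mathsf d_x|^2(|u_y|-A\mu)_+^2\\
 &\preceq\gamma^2\big(A+\Lambda(\ell^{-1/6}+A^{-1/4})\big)^2 .
\end{align*}
Thus $H(\Lambda)$ implies $H(\Lambda')$ with
\[
 \Lambda'=\lambda^{-C_1\kappa}\big(A+\Lambda(\ell^{-1/6}+A^{-1/4})\big),
\]
where $C_1$ is absolute and in particular independent of $\Lambda$ and $A$. Choose $A=\lambda^{-4(C_1+1)\kappa}$. For $\kappa_0$ small, this gives $\Lambda'\le\lambda^{-(5C_1+4)\kappa}+2\lambda^\kappa\Lambda$. After $\lceil3/\kappa\rceil$ steps we obtain $H(\lambda^{-(5C_1+4)\kappa})$, which is the theorem. \qed

\medskip

Lemma \ref{lem:rem} now applies with $\epsilon=\lambda$, and $G(x,y)\preceq m(x-y)$. Using interior elliptic estimates on polynomially many unit balls, Corollary \ref{cor:apriori} near $y$ and at infinity, and \eqref{eq:brackets}, we deduce
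\begin{equation}\label{eq:sharp}
 \|u_y/m_y\|_\infty\preceq1,\qquad\nabla_{x,y}G(x,y)\preceq m(x-y)\ \ (|x-y|\ge3),\qquad\|u_aG\chi\|\preceq[\chi]\ \ (|a|\le\lambda^{-3}).
\end{equation}

\section{Limits of the first and second moments}\label{sec:second}

\subsection{First moment}

Lemma \ref{lem:rem} with $\epsilon=\lambda$ gives, for every $y$ and every shell $S$ of radius at most $3L$,
\begin{equation}\label{eq:wS}
 \|w_y\|_{L^2(S)}\preceq\ell^{-1/3}.
\end{equation}
It also gives $\E G(x,0)-M(x)\preceq\lambda$ for all $x$. Since $M-\sg_1\preceq\lambda^2$ on $B(0,K)$, we find $\theta-\theta_0\preceq\lambda$. Therefore
\begin{equation}\label{eq:k}
 k-k_0\preceq\lambda^3,\qquad 2\im k-\lambda^2(\alpha+\Sigma)\preceq\lambda^3 .
\end{equation}
For $\ell/(4K)\le|x|\le3L$, we conclude that
\begin{equation}\label{eq:meanfar}
 \E G(x,0)-M(x)\preceq\mu\ell^{-1/3},\qquad M(x)-\sg_{k_0}(x)\preceq\lambda\mu .
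\end{equation}
This proves \eqref{eq:mean}.

\subsection{The transport solution}

The diffusion approximation is classical. We include a proof of the pointwise form that we need.

\begin{lemma}\label{lem:rt}
Let $|h|,|h_0|\le2K$.
\begin{enumerate}
\item[(i)] $|\mI_n(r;h,h_0)|\le\mI_n(r;0,0)$ and $\sum_{n\ge0}\mI_n(r;0,0)\le C(|r|^{1-d}+\alpha^{-1})$. For each $\alpha$, $\|\mI_n(\cdot;0,0)\|_\infty\to0$ as $n\to\infty$.
\item[(ii)] $|\mC_\alpha(r;h,h_0)-\mC_\alpha(r';h,h_0)|\le C\alpha^{-1}|r-r'|^{1/2}$ for $|r|,|r'|\ge1/(2K)$.
\item[(iii)] For $r\ne0$, $\alpha^{1-d/2}\mC_\alpha(\alpha^{-1/2}r;h,h_0)\to\mathsf I(r)\mathsf J(h)\mathsf J(h_0)$ as $\alpha\to0$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The first inequality holds because $\hat R\ge0$. One of the steps in \eqref{eq:In} has length at least $|r|/(n+1)$, so
\begin{equation}\label{eq:fewn}
 \mI_n(r;0,0)\le C_n|r|^{1-d}e^{-\Sigma|r|/2}.
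\end{equation}
The integral of $\mI_n(\cdot;0,0)$ is at most $C\varrho^n$, with $\varrho=\Sigma/(\Sigma+\alpha)$. Since $\spp_0\in L^{4/3}$, the fourfold convolution $\spp_0^{*4}$ is bounded. For $n\ge4$ we obtain $\mI_n(\cdot;0,0)\le C\spp_0^{*4}*\mI_{n-4}(\cdot;0,0)\le C\varrho^{n-4}$.

(ii) Isolating the last step gives $\mC_\alpha(r)=\int\spp_\alpha(r-a)F(a,\widehat{r-a})\,da$, with $|F|+|\nabla_\omega F|\le C(|a|^{1-d}+\alpha^{-1})$. Let $\delta=|r-r'|\le1/(8K)$. The region $|a-r|\le2\delta$ contributes $O(\delta/\alpha)$ to the difference. Differentiating the integrand elsewhere gives $O(\delta|\ln\delta|/\alpha)$. Larger $\delta$ are covered by (i).

(iii) On $L^2(\Sm)$, let $\mathsf P$ have kernel $c_d\hat R(\omega-\omega')$, and set
\[
 T_\xi=(\alpha+\Sigma+i\xi\cdot\omega)^{-1},\qquad\mathcal R_\xi=(\alpha+i\xi\cdot\omega+\Sigma-\mathsf P)^{-1}.
\]
By \eqref{eq:fewn}, we may replace $\mC_\alpha$ by $\mathcal T=\sum_{n\ge8}\mI_n$, whose Fourier transform is
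\[
 \hat{\mathcal T}(\xi)=c_d\int_{\Sm}e^{-i\omega\cdot h}\,(T_\xi\mathsf P)^8\mathcal R_\xi[e^{i\omega\cdot h_0}]\,d\omega .
\]
The operator $\Sigma-\mathsf P$ is nonnegative, and $0$ is a simple isolated eigenvalue with constant eigenfunction. For $\xi\ne0$ and $\alpha\ge0$, the operator $\alpha+i\xi\cdot\omega+\Sigma-\mathsf P$ is therefore injective, and it is Fredholm of index zero. Also $\|T_\xi\mathsf P\|\le C\aver\xi^{-1/2}$, with the same bound for its $\xi$-derivatives. Hence, for any $\xi_0>0$, $\mathcal R_\xi$ is bounded and $|\hat{\mathcal T}|+|\Delta\hat{\mathcal T}|\le C|\xi|^{-4}$ on $|\xi|\ge\xi_0$, uniformly in $\alpha\le1$.

For small $\xi_0$ and $\alpha$, analytic perturbation theory gives on $|\xi|\le\xi_0$
\[
 \hat{\mathcal T}(\xi)=\frac{a(\xi)}{\alpha+e(\xi)}+O_{C^2}(1),\qquad a(0)=c_d|\Sm|\,\mathsf J(h)\mathsf J(h_0),\qquad e(\xi)=\mathsf D|\xi|^2+O(|\xi|^3).
\]
Here $a$ and $e$ are analytic, and we used $(\Sigma-\mathsf P)\omega_j=\Sigma_{\rm tr}\omega_j$. So $|\Delta\hat{\mathcal T}|\le C(\alpha+|\xi|^2)^{-2}$ there. In the formula
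\[
 |X|^2\mathcal T(X)=-(2\pi)^{-d}\int e^{iX\cdot\xi}\Delta\hat{\mathcal T}(\xi)\,d\xi,
\]
put $X=\alpha^{-1/2}r$ and rescale $\xi$ by $\alpha^{1/2}$. Since $d<4$, dominated convergence gives (iii).
\end{proof}

\subsection{Second moments}

\begin{proposition}\label{prop:second}
Under the assumptions of Theorem \ref{thm:rule},
\[
 \E\tilde\phi^\lambda(r,x,y)\overline{\tilde\phi^\lambda(r,x',y')}-\mC_\alpha(r;x'-x,y'-y)\preceq\lambda^{1/36},\qquad
 \E\tilde\phi^\lambda(r,x,y)\tilde\phi^\lambda(r,x',y')\preceq\lambda^{1/36}.
\]
\end{proposition}

\begin{proof}
Fix $|h_0|\le2K$. For $|h|\le2K$, let $\Gamma(x,h)=\E\,u_0(x)\overline{u_{h_0}(x+h)}$. By \eqref{eq:sharp}, $\Gamma(x,h)\preceq m(x)m(x+h-h_0)$. Every shell satisfies $|S\cap B(a,s)|\le Cs^{d-1}$, and hence
\begin{equation}\label{eq:mS}
 \|m_a\|_{L^2(S)}\preceq1\qquad\text{for all }a.
\end{equation}

\paragraph{Ladder equation on shells.}
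Insert \eqref{eq:dec} for $u_0(x)$ and apply \eqref{eq:ibp}. This gives
\begin{equation}\label{eq:ladder}
 \Gamma(x,h)=M(x)\overline{M(x+h-h_0)}+\lambda^2\!\iint\! M(v)\overline{M(v+h-h_1)}R(h_1)\Gamma(x-v,h_1)\,dv\,dh_1+\Xi(x,h),
\end{equation}
where, with $\mathsf d_b=u_b-M_b$ as before,
\begin{align*}
 \Xi(x,h)={}&M(x)\overline{\E w_{h_0}(x+h)}+\E\,w_0(x)\overline{u_{h_0}(x+h)}\\
 &+\lambda^2\iint M(x-a)R(a-b)\,\E\big[u_0(a)\overline{u_{h_0}(b)\,\mathsf d_b(x+h)}\big]\,da\,db .
\end{align*}
We claim that for every shell $S$ centered at $0$ of radius at most $3L$,
\begin{equation}\label{eq:XiS}
 \|\Xi(\cdot,h)\|_{L^1(S)}\preceq\ell^{-1/3}.
\end{equation}
For the first two terms this follows from \eqref{eq:wS} and \eqref{eq:mS}. Test the third against a deterministic function $|\chi|\le\one_S$, and set
\[
 Q(a,b)=\int\overline{\chi(x)M(x-a)}\,\mathsf d_b(x+h)\,dx .
\]
Since $\E\mathsf d_b=\E w_b$, we have $\E Q\preceq\ell^{-1/3}$. For $|b|\le\lambda^{-3}$, \eqref{eq:poinc}, \eqref{eq:sharp} and \eqref{eq:mS} give
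\[
 \tilde Q(a,b)\preceq\lambda\,[\one_{S+h}]\,\|M_a\|_{L^2(S)}\preceq\lambda\ell^{1/6}=\ell^{-1/3}.
\]
For larger $b$ we have $Q\preceq\ell^{1/2}$, and the decay of $u_0$ makes the contribution negligible. Since $\lambda^2\iint|R(a-b)|m(a)m(b-h_0)\,da\,db\le C$, the claim follows.

Every other term of \eqref{eq:ladder} is $O(|x|^{-N})$ for $|x|\ge3L$. Summing \eqref{eq:XiS} over shells therefore gives $\|\Xi(\cdot,h)\|_1\preceq\ell^{2/3}$.

\paragraph{Passage to radiative transfer.}
The large-argument asymptotics of $\sg_k$, the expansion $|v+h|=|v|+\hat v\cdot h+O(1/|v|)$ and \eqref{eq:k} show that, for $|h|\le4K$,
\begin{equation}\label{eq:go}
 M(v)\overline{M(v+h)}-\mu^2\spp_\alpha(v/\ell)e^{-i\hat v\cdot h}\preceq\big(\lambda+\aver v^{-1}\big)\big(m(v)^2+m(v+h)^2\big).
\end{equation}
The right side has $L^1$ norm $\preceq\ell^{1/2}$, and it is $\preceq\lambda\mu^2$ for $|v|\ge\ell/(8K)$. Define $\Gamma_0(x,h)=\mu^2\mI_0(x/\ell;h,h_0)$ and
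\[
 \mK F(x,h)=\lambda^2\mu^2\iint\spp_\alpha(v/\ell)e^{-i\hat v\cdot(h-h_1)}R(h_1)F(x-v,h_1)\,dv\,dh_1 .
\]
From now on $S$ is centered at $0$, with radius in $[\ell/(2K),L]$, so that $\mu^2|S|\preceq1$. In a convolution evaluated at $x$, one of the two arguments has length at least $|x|/2$. Thus \eqref{eq:ladder}--\eqref{eq:go} give $\Gamma=\Gamma_0+\mK\Gamma+\Xi_0$, where
\[
 \|\Xi_0(\cdot,h)\|_1\preceq\ell^{2/3},\qquad\|\Xi_0(\cdot,h)\|_{L^1(S)}\preceq\ell^{-1/3},\qquad\Xi_0(x,h)\preceq\mu^2\ \text{ for }|x|\ge\ell/(4K).
\]
The last bound holds separately for $\Gamma$, $\Gamma_0$ and $\mK\Gamma$.

Integrating out the intermediate offsets gives $\mK^n\Gamma_0=\mu^2\mI_n(x/\ell;h,h_0)$ and
\[
 \mK^{n+1}F(x,h)=\lambda^2\mu^2\iint\mI_n\big((x-a)/\ell;h,h_1\big)R(h_1)F(a,h_1)\,da\,dh_1 .
\]
By Lemma \ref{lem:rt}(i), $\mK^n\Gamma\to0$, so $\Gamma=\sum_{n\ge0}\mK^n(\Gamma_0+\Xi_0)$. For $x\in S$, the same lemma gives
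\[
 \sum_{n\ge1}|\mK^n\Xi_0(x,h)|\preceq\lambda^2\sup_{|h_1|\le K}\int\big(|x-a|^{1-d}+\mu^2\big)|\Xi_0(a,h_1)|\,da\preceq\mu^2\ell^{-1/9}.
\]
Here we used the pointwise bound on $\Xi_0$ when $|x-a|\le\ell^{8/9}$, and the $L^1$ bound otherwise. By \eqref{eq:meanfar} and \eqref{eq:go}, the product of the means differs from $\Gamma_0$ by $\preceq\mu^2\ell^{-1/3}$ on $S$. Hence
\begin{equation}\label{eq:shell1}
 \int_S\Big|\E\,\tilde u_0(x)\overline{\tilde u_{h_0}(x+h)}-\mu^2\mC_\alpha(x/\ell;h,h_0)\Big|\,dx\preceq\ell^{-1/9}.
\end{equation}

\paragraph{Circularity.}
The function $\Gamma'(x,h)=\E\,u_0(x)u_{h_0}(x+h)$ satisfies \eqref{eq:ladder} with the conjugations removed, and \eqref{eq:XiS} holds with the same proof. The convolution kernel is now $\mathsf k_h(v)=M(v)M(v+h)$, with $|h|\le3K$, and it oscillates. The identity $(AB)^{-1}=\int_0^1(tA+(1-t)B)^{-2}dt$ gives
\[
 \hat{\mathsf k}_h(\xi)=\int_0^1e^{it\xi\cdot h}\,(-\Delta-k_t^2)^{-2}(h)\,dt,\qquad k_t^2=k^2-t(1-t)|\xi|^2 .
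\]
The kernel of $(-\Delta-k^2)^{-2}$ is $(2k)^{-1}\partial_k\sg_k$. Since $\im k_t>0$ and $0\le\operatorname{Re}k_t\le2$, the integrand is bounded by $C(1+|k_t|^{-2})$.

For $|\xi|\le1$, we have $|k_t|^2\ge\frac12$. For $|\xi|\ge1$, write $k_t^2=\beta+|\xi|^2(t-\frac12)^2$ with $\beta=k^2-|\xi|^2/4$, and use
\[
 \int_\Rm\frac{ds}{|s^2+\beta|}\le C|\beta|^{-1/2}\ln\frac{2|\beta|}{\im\beta}.
\]
We obtain $\hat{\mathsf k}_h(\xi)\preceq1+||\xi|^2-4k^2|^{-1/2}$. By Lemma \ref{lem:restr}, $\|\mathsf k_h*F\|_{L^2(S)}\preceq\ell^{1/6}\|F\|_2$.

Split $\Gamma'(a,h_1)$ at $|a|=\ell^{2/3}$. The inner part has $L^1$ norm $\preceq\ell^{2/3}$. Its contribution to the integral term has $L^1(S)$ norm $\preceq\lambda^2\mu^2|S|\ell^{2/3}\preceq\ell^{-1/3}$. The outer part has $L^2$ norm $\preceq\ell^{(2-d)/3}$, and contributes $\preceq\lambda^2|S|^{1/2}\ell^{1/6}\ell^{(2-d)/3}\preceq\ell^{(d-4)/6}$. With \eqref{eq:meanfar}, this gives
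\begin{equation}\label{eq:shell2}
 \int_S\big|\E\,\tilde u_0(x)\tilde u_{h_0}(x+h)\big|\,dx\preceq\ell^{-1/6}.
\end{equation}

\paragraph{Removal of the average.}
By stationarity, the proposition concerns the covariances in \eqref{eq:shell1} and \eqref{eq:shell2} at the single point $x_*=\ell r+x-y$, with $h=x'-x$ and $h_0=y'-y$. Let $S$ have radius $|x_*|$, let $\delta=\lambda^{1/18}$, and set
\[
 U=\{a:\ ||a|-|x_*||\le\delta,\ |\hat a-\hat x_*|\le\delta\}\subset S,\qquad |U|\ge c\,\delta^3\mu^{-2}.
\]
For $a\in U$, choose a rotation $O$ with $O\hat x_*=\hat a$ and $|O-I|\le C\delta$. The covariances take the same values at $(x_*,h,h_0)$ and at $(Ox_*,Oh,Oh_0)$. The latter point is within $C\delta$ of $(a,h,h_0)$. By \eqref{eq:sharp}, the values at $(x_*,h,h_0)$ and at $(a,h,h_0)$ thus differ by $\preceq\delta\mu^2$.

Also $|a/\ell-r|\preceq\delta$, so Lemma \ref{lem:rt}(ii) applies. Averaging over $U$ and using \eqref{eq:shell1} and \eqref{eq:shell2}, both errors in the statement are $\preceq\delta^{1/2}+\delta^{-3}\ell^{-1/9}\le2\lambda^{1/36}$.
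\end{proof}

\section{Higher moments and the summation rule}\label{sec:higher}

We regard the Hessian $\partial^2G(x,y)$ as the operator with kernel $\partial_a\partial_bG(x,y)$.

\begin{lemma}\label{lem:hess}
For $\ell/(2K)\le|x-y|\le L$,
\[
 \|\partial G(x,y)\|_2\preceq\mu,\qquad\|\partial^2G(x,y)\|\preceq\lambda\mu .
\]
\end{lemma}

\begin{proof}
Take $y=0$. The first bound follows from \eqref{eq:sharp} and $\lambda\|m_xm_y\|_2\le C\lambda\mu\|m\|_2\le C\mu$. The Hessian has kernel
\[
 \lambda^2u_x(a)G(a,b)u_y(b)+\lambda^2u_y(a)G(a,b)u_x(b).
\]
Since $\lambda\mu=\lambda^2\ell^{1-d/2}$, it suffices by \eqref{eq:sharp} to prove that $\|m_xGm_y\|\preceq\ell^{1-d/2}$. For $d=2$, this follows from Proposition \ref{prop:apriori} and \eqref{eq:brackets}.

For $d=3$, write $m=\sum_sm^{(s)}$ over dyadic $s\ge1$, where $m^{(1)}$ lives on the unit ball and $m^{(s)}$ on $s/2<|a|\le s$. Then $[m^{(s)}_x]+[m^{(s)}_y]\preceq s^{-1/2}\aver{s/\ell}^{-2}$ and $\|m^{(s)}\|_2\le Cs^{1/2}$. If $st>|x-y|/4$, Proposition \ref{prop:apriori} gives
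\[
 \|m_x^{(s)}Gm_y^{(t)}\|\preceq\ell^{-1/2}\aver{s/\ell}^{-2}\aver{t/\ell}^{-2}.
\]
Otherwise the two supports are at distance at least $|x-y|/2$, so $G(a,b)\preceq\mu=\ell^{-1}$ between them. The Hilbert--Schmidt norm is then $\preceq\ell^{-1}(st)^{1/2}\preceq\ell^{-1/2}$. The sum over $s$ and $t$ costs only logarithms.
\end{proof}

\begin{proposition}\label{prop:wick}
Let each of $F_1,\dots,F_n$ be $\mu^{-1}\tilde G(x_j,y_j)$ or its conjugate, with $\ell/(2K)\le|x_j-y_j|\le L$. Suppose that $\E|F_j|^2\le\sigma^2$ for all $j$, and that $\sigma^2\ge\lambda^\kappa$. Then
\[
 \Big|\E\prod_{j=1}^nF_j-\sum_{\mathcal P}\prod_{\{i,j\}\in\mathcal P}\E F_iF_j\Big|\le C_n\lambda^{1/2}\sigma^n,
\]
where $\mathcal P$ runs over the pairings of $\{1,\dots,n\}$.
\end{proposition}

\begin{proof}
Set $T_j=\int_0^1DF_1(\mathsf n_t)\cdot DF_j(\mathsf n)\,dt$. By \eqref{eq:cov}, $\E T_j=\E F_1F_j$ and
\begin{equation}\label{eq:rec}
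 \E\prod_{j=1}^nF_j=\sum_{j=2}^n\E\Big[T_j\prod_{i\ne1,j}F_i\Big].
\end{equation}
The gradient of $T_j$ with respect to $(\mathsf n,\mathsf n')$ has norm at most
\[
 \int_0^1\Big(\|D^2F_1(\mathsf n_t)\|\,\|DF_j(\mathsf n)\|_2+\|DF_1(\mathsf n_t)\|_2\,\|D^2F_j(\mathsf n)\|\Big)dt\preceq\lambda,
\]
by Lemma \ref{lem:hess}. So \eqref{eq:poinc} gives $\|\tilde T_j\|_{L^q(\Omega)}\le C_q\lambda^{1/2}\sigma^2$ for every $q$. The required smallness of $\kappa_0$ does not depend on $n$ or $q$.

Apply \eqref{eq:rec} first with $n$ even and the factors alternately equal to $F_i$ and $\overline{F_i}$. H\"older's inequality gives $\|F_i\|_{L^n}^n\le C_n\sigma^2\|F_i\|_{L^n}^{n-2}$, so $\|F_i\|_{L^n}\le C_n\sigma$. In the general case, replacing $T_j$ by its mean in \eqref{eq:rec} therefore costs at most $C_n\lambda^{1/2}\sigma^n$. Induction on $n$ concludes the proof.
\end{proof}

\section{Statistics in the kinetic and diffusive regimes}\label{sec:final}

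\begin{proof}[Proof of Theorem \ref{thm:rule}]
The mean was treated in \eqref{eq:meanfar}. For $\kappa_0$ and $\lambda$ small, the errors in Proposition \ref{prop:second} are at most $\lambda^{1/40+\kappa}\le\lambda^{1/40}\sigma^2$. In particular $\E|\tilde\phi^\lambda|^2\le\sigma^2$, and Proposition \ref{prop:wick} applies. Up to the stated error, only the pairings that match each field with a conjugate field contribute. These correspond to the permutations $\pi$.
\end{proof}

\begin{proof}[Proof of Theorems \ref{thm:kin} and \ref{thm:diff}]
In the kinetic regime, Theorem \ref{thm:rule} gives the convergence of all centered moments. The limit of $|\E\phi^\lambda|^2$ follows from \eqref{eq:mean}.

In the diffusive regime, apply Theorem \ref{thm:rule} at $\alpha^{-1/2}r$. By Lemma \ref{lem:rt}(iii) and $\lambda^\kappa\le\alpha$, we have $\sigma^2\le C\alpha^{d/2-1}$, and the centered moments of $\psi^\lambda$ converge to those of $\mathsf I(r)^{1/2}\Psi$. By \eqref{eq:mean},
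\[
 |\E\psi^\lambda|\le C\alpha^{-1/4}\big(e^{-c|r|/\sqrt\alpha}+\lambda^{1/2}\big)\to0 .
\]
Gaussian vectors are determined by their moments, so the finite dimensional distributions converge in both regimes.

On any fixed ball and for small $\lambda$, the field $\phi^\lambda$ solves the elliptic equation
\[
 \big(\Delta_x+\Delta_y+2z-\lambda V(\ell r+x)-\lambda V(y)\big)\phi^\lambda=0 .
\]
Interior estimates bound its $C^{j+1}$ norm on a smaller ball by its $L^2$ norm, times a polynomial in local norms of $V$ and its derivatives. Both factors have uniformly bounded moments. The bound passes to $\E\phi^\lambda$, and the same argument applies to $\psi^\lambda$. This gives tightness in $C^j(B)$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:scint}]
The squared modulus of a circular Gaussian variable is exponential, which gives the diffusive case. For the kinetic case, let $Z$ be circular Gaussian with variance $s$ and let $a\in\mathbb C$. Then $|a+Z|^2$ has mean $|a|^2+s$ and variance $2|a|^2s+s^2$, whatever the phase of $a$. Apply Theorem \ref{thm:kin} along subsequences on which $\E\phi^\lambda$ converges.
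\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:self}]
For deterministic $f\in L^2$, \eqref{eq:poinc} and \eqref{eq:sharp} give $\int f\tilde u_y\preceq\lambda[1]\|f\|_2\preceq\|f\|_2$. By duality, every $F\in L^2(\Omega)$ satisfies $\int|\E F\tilde u_y(a)|^2da\preceq\E|F|^2$. After rescaling,
\[
 \int_{\mathcal O}\big|\E\,F\,\tilde\psi^\lambda(r',x',y')\big|^2dr'\preceq\ell^{-1}\,\E|F|^2 .
\]
Take $F=\tilde\psi^\lambda(r,x,y)$ or its conjugate, for which $\E|F|^2\preceq1$ uniformly in $r\in\mathcal O$. It follows that every sequence of parameters has a subsequence along which all cross-covariances between $r$ and $r'$ tend to zero, for rational offsets and almost every $(r,r')\in\mathcal O^2$.

For such pairs, Proposition \ref{prop:wick} and tightness show that $\psi^\lambda(r,\cdot,\cdot)$ and $\psi^\lambda(r',\cdot,\cdot)$ converge jointly to independent fields. By dominated convergence, the average in the statement has mean tending to $\E\Phi(\Psi)$ and variance tending to zero along the subsequence. Since the initial sequence was arbitrary, the corollary follows.
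\end{proof}

\paragraph{Comparison with existing work.}
Theorems \ref{thm:kin} and \ref{thm:diff} are the Helmholtz counterparts of the kinetic and diffusive theorems of \cite{BN1,BN2}. Backscattering is retained, the source may be a point, and the optical depth is polynomial rather than doubly logarithmic. The scalings differ, so our results do not imply theirs.

The closest work for static media is \cite{BDH2}, which reaches explicit values of $\kappa$ on the lattice, up to $2/13$ for $d=2$ and $2/9$ for $d=3$. It determines macroscopic averages of $|G|^2$. The concentration estimate behind it bounds the fluctuation of an entry by $\lambda\|G\|_{\ell^1\to\ell^4}^2$, which does not decay with distance. For $d=3$ the field at one mean free path has size $\lambda^2$, and a bound at that size, as in Theorem \ref{thm:point}, is what gives access to its law.

\paragraph{Limitations and extensions.}
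We have not optimized $\kappa_0$ or the exponent $1/40$. The proof needs absorption $\alpha\ge\lambda^\kappa$, and says nothing about the limit $\eta\to0$ at fixed $\lambda$. Isotropy provides a scalar self-energy and turns averages over shells into pointwise statements. Gaussianity of the medium is used in \eqref{eq:poinc}--\eqref{eq:cov}. The speckle statistics of anisotropic or non-Gaussian media, and of media with boundaries, are not treated here.

\end{document}
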